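\documentclass{amsart}
\usepackage{amssymb,amsmath}

\def\AA{{\mathbb A}}
\def\RR{{\mathbb R}}
\def\CA{{\mathcal A}}
\def\CB{{\mathcal B}}
\def\CF{{\mathcal F}}
\def\CT{{\mathcal T}}
\def\GL{\operatorname{GL}}
\def\SU{\operatorname{SU}}
\def\tr{\operatorname{tr}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Converse theorems and twists of small rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Assuming the generalized Riemann hypothesis for Rankin--Selberg $L$-functions, we show that a converse theorem for $\GL_n$ over a number field needs twists of rank proportional to $n$. For $n \geq 12m+28$ we construct an everywhere unramified tempered representation of $\GL_n(\AA)$ whose twists by all cusp forms of rank at most $m$ have the expected analytic properties, but which does not agree at almost all places with any automorphic representation. A zero-free strip of any fixed width suffices, at the cost of a larger constant. In particular, the conjecture of Cogdell and Piatetski-Shapiro that twists by characters suffice is incompatible with the generalized Riemann hypothesis.
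\end{abstract}

\section{Introduction}

A {\em converse theorem} recognizes automorphic representations by their $L$-functions. Let $K$ be a number field with adele ring $\AA$, and let $\Pi = \otimes \Pi_v$ be an irreducible admissible representation of $\GL_n(\AA)$. We always assume that its central character is trivial on $K^{\times}$ and that its Euler product converges in a half-plane. For a cuspidal representation $\tau$ of a smaller general linear group, one calls $L(s,\Pi \times \tau)$ {\em nice} if it and its dual are entire, are bounded in vertical strips, and satisfy
$$L(s,\Pi\times\tau) = \varepsilon(s,\Pi\times\tau)L(1-s,\Pi^{\vee}\times\tau^{\vee}).$$
One calls $\Pi$ {\em quasi-automorphic} if it agrees with an automorphic representation at all but finitely many places. This is the conclusion that is needed in applications to functoriality.

Let $m(n)$ be the least $m\geq 1$ such that $\Pi$ is quasi-automorphic whenever $L(s,\Pi\times\tau)$ is nice for all cuspidal $\tau$ of rank at most $m$. Jacquet, Piatetski-Shapiro and Shalika~\cite{JPSS3} showed that $m(3)=1$, and Cogdell and Piatetski-Shapiro~\cite{CPS1,CPS2} showed that $m(n) \leq n-2$ for $n\geq 3$. The last section of~\cite{CPS2} contains two conjectures. The first, attributed to Jacquet, asserts that twists of rank at most $n/2$ force $\Pi$ itself to be cuspidal. The second asserts that $m(n)=1$ for every $n$. It would imply the existence of all weak tensor product lifts.

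The local analogue of Jacquet's conjecture is a theorem of Chai~\cite{Chai} and of Jacquet--Liu~\cite{JL}, and the bound $n/2$ is known to be sharp there in many cases~\cite{ALST}. Globally, Piatetski-Shapiro observed that twists by characters do not force $\Pi$ itself to be automorphic once $n\geq 4$ (see~\cite{Cog}). Examples of local origin, however, alter an automorphic representation at only finitely many places, and so they say nothing about $m(n)$. We know of no nontrivial lower bound for $m(n)$ in the literature, conditional or otherwise.

The goal of this paper is to determine the order of growth of $m(n)$ under the generalized Riemann hypothesis (GRH). We show that, over every number field, GRH for Rankin--Selberg $L$-functions implies
$$m(n) > \frac{n-28}{12}.$$
The precise statements are Theorem~\ref{thm:main} and Corollary~\ref{cor:order}. Thus Jacquet's conjecture predicts the right order of magnitude even for quasi-automorphy, and the second conjecture of~\cite{CPS2} fails for $n \geq 40$. We emphasize that these results are conditional. The hypothesis can be weakened to a zero-free strip of arbitrary fixed width (Definition~\ref{def:Z}), but we have not been able to remove it.

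A heuristic count explains why there should be room for such examples. One expects about $X^{m+1}$ twists of rank $m$ and analytic conductor at most $X$ (cf.~\cite{BM}). The functional equation of such a twist involves the Euler factors of $\Pi$ at primes of norm up to about $X^{n/2}$. For $n>2m+2$ there are therefore more unknowns than equations. Booker, Lee and Zubrilina~\cite{BLZ} use counts of this kind to predict converse theorems for $\GL_2$. Linear problems with a similar surplus of unknowns occur in Fourier interpolation, in the work of Kulikov--Nazarov--Sodin~\cite{KNS}; see also Bondarenko--Radchenko--Seip~\cite{BRS} for the connection with $L$-functions. Our problem is nonlinear because of the Euler product, and we solve it with a fixed point theorem.

In section~\ref{sec:RS} we recall the theory of Rankin--Selberg $L$-functions, and use our hypothesis to show that the coefficients of distinct cusp forms are nearly orthogonal on prime powers. Section~\ref{sec:count} bounds the number of twists, by an argument modeled on that of Brumley--Thorner--Zaman~\cite{BTZ}. In section~\ref{sec:infinity} we choose the archimedean components of $\Pi$.

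In section~\ref{sec:euler} we use orthogonality to control all twists at once. Given a small function $H_{\tau}$ on a vertical line for each $\tau$, we write down Satake parameters for which $\log L(s,\Pi\times\tau)$ is the Cauchy integral of $H_{\tau}$, up to a function that continues past the critical line. In section~\ref{sec:fixed} we use the formula underlying the approximate functional equation (\cite{IK}, section 5.2) to turn the functional equations into a fixed point problem for the family $(H_{\tau})$, and we solve this problem. Section~\ref{sec:main} deduces the main results.

\section{Rankin--Selberg $L$-functions} \label{sec:RS}

Fix $K$ and an integer $m \geq 1$; all implied constants may depend on them. Let $\CA(m)$ be the set of unitary cuspidal automorphic representations of the groups $\GL_j(\AA)$ with $1\leq j\leq m$. For $\tau$ in $\CA(m)$, the contragredient is the complex conjugate $\bar\tau$. We fix a set $\CT$ of representatives for $\CA(m)$ modulo twists by $|\det|^{it}$, $t \in \RR$.

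We write $L = L_{\infty}L_f$ for the factorization of a complete $L$-function into its archimedean and finite parts, and $q_v$ for the norm of a finite place $v$. Define $\lambda_{\tau}(v^k)$ and $\mu_{\tau,a}$ by
$$\log L_f(s,\tau) = \sum_{v}\sum_{k\geq 1} \frac{\lambda_{\tau}(v^k)}{k q_v^{ks}}, \qquad L_{\infty}(s,\tau) = \prod_a \Gamma_{\RR}(s+\mu_{\tau,a}),$$
where $\Gamma_{\RR}(s) = \pi^{-s/2}\Gamma(s/2)$. Let $N_{\tau}$ be the norm of the conductor of $\tau$, and set
$$C(\tau,t) = N_{\tau}\prod_a (3+|\mu_{\tau,a}+it|).$$
The analytic conductor $C(\tau\times\bar\tau',t)$ of a pair is defined in the same way.

\begin{thm}[\cite{JPSS,JS,Sh,MW,GS,RS,BH,HB}] \label{thm:RS}
Let $\tau,\tau'$ lie in $\CA(m)$.
\begin{enumerate}
\item $L(s,\tau\times\bar\tau')$ is meromorphic of finite order, satisfies the standard functional equation, and has no zeros with $\Re s\geq 1$. It is entire unless $\tau'$ is a twist of $\tau$ by some $|\det|^{it}$. If $\tau'=\tau$, its poles are simple and lie at $0$ and $1$.
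\item For finite $v$, the power series $\log L(s,\tau_v\times\bar\tau_v)$ in $q_v^{-s}$ has nonnegative coefficients.
\item For real $t,y$ one has $C(\tau\times\bar\tau',t-y) \ll C(\tau,t)^m C(\tau',y)^m$.
\end{enumerate}
\end{thm}

We also need the description of the local factors (see the appendix to~\cite{RS}). At any place, $\tau_v$ is induced from representations $\rho_a|\det|^{e_a}$ with $\rho_a$ unitary and square-integrable. The $e_a$ lie in $(-\frac12,\frac12)$ and form a multiset stable under negation. One has
\begin{equation} \label{eq:local}
L(s,\tau_v) = \prod_a L(s+e_a,\rho_a), \qquad L(s,\tau_v\times\bar\tau'_v) = \prod_{a,b} L(s+e_a+e'_b,\rho_a\times\bar\rho'_b).
\end{equation}
Local factors have no zeros. The functions $L(s,\rho_a)$ and $L(s,\rho_a\times\bar\rho_b')$ have no poles with $\Re s>0$, and $L(s,\rho_a\times\bar\rho_a)$ has a pole at $s=0$. In particular $\log L_f(s,\tau\times\bar\tau')$ is uniformly bounded for $\Re s\geq 3$. The functional equation and Stirling's formula then give, for $A \geq 2$,
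\begin{equation} \label{eq:left}
L_f(-A+it,\tau\times\bar\tau') \ll_A C(\tau\times\bar\tau',t)^{A+1/2}.
\end{equation}

Our hypothesis is the following.

\begin{defn} \label{def:Z}
Let $0<\delta\leq\frac14$. We say that $Z(m,\delta)$ holds if, for all $\tau,\tau'$ in $\CA(m)$, the function $L_f(s,\tau\times\bar\tau')$ has no zeros with $\Re s>1-2\delta$.
\end{defn}

By GRH we mean, as in section 5.7 of~\cite{IK}, that the zeros of these functions in the strip $0<\Re s<1$ lie on the critical line. This gives $Z(m,\frac14)$ for all $m$. For the rest of this section we assume $Z(m,\delta)$. For $\tau,\tau'$ in $\CT$, let $[\tau=\tau']$ be $1$ if $\tau=\tau'$ and $0$ otherwise.

\begin{lemma} \label{lem:logder}
Let $\tau,\tau'$ lie in $\CT$, and let $\eta>0$. For $\Re w\geq 1-2\delta+\eta$,
$$-\frac{L_f'}{L_f}(w,\tau\times\bar\tau') - \frac{[\tau=\tau']}{w-1} \ll_{\eta} \log C(\tau\times\bar\tau',\Im w).$$
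\end{lemma}
\begin{proof}
The function $f(w) = \big(\frac{w-1}{w+3}\big)^{[\tau=\tau']}L_f(w,\tau\times\bar\tau')$ is holomorphic and nonzero for $\Re w>1-2\delta$. By~(\ref{eq:left}) and the Phragm\'en--Lindel\"of principle, $\log|f(w)|$ is bounded above there by a constant multiple of $\log C(\tau\times\bar\tau',\Im w)$. For $\Re w\geq 3$, the function $\log f$ is bounded. The claim follows from the Borel--Carath\'eodory inequality on discs centered on the line $\Re w = 4$.
\end{proof}

We do not assume the Ramanujan conjecture, since the hypothesis already gives a sufficient approximation to it.

\begin{lemma} \label{lem:ram}
For $\tau$ in $\CT$ and every place $v$, one has $|e_a|\leq\frac12-\delta$. In particular,
$$|\lambda_{\tau}(v^k)|\leq m q_v^{k(1/2-\delta)}, \qquad \Re\mu_{\tau,a}\geq\delta-\tfrac12.$$
\end{lemma}
\begin{proof}
By~(\ref{eq:local}), $L(s,\tau_v\times\bar\tau_v)$ has a pole at $2|e_a|$. It thus suffices to show that it has no pole in the interval $(1-2\delta,1)$. If $v$ is archimedean, such a pole would be a zero of $L_f(s,\tau\times\bar\tau)$, because the complete $L$-function is holomorphic there.

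For the finite places, write $-(L_f'/L_f)(w,\tau\times\bar\tau) = \sum_{x\geq 2}a(x)x^{-w}$, and fix $\sigma$ in $(1-2\delta,1)$. Let $\phi$ be smooth and supported in $(-1,1)$, with $\phi(0)=1$. On the line $\Re w=\sigma$, the Mellin transform of $y\mapsto\phi(y-x)$ is $O(x^{\sigma-1}(1+|w|/x)^{-2})$. Mellin inversion and Lemma~\ref{lem:logder} give $a(x)\ll_{\tau,\sigma}x^{\sigma}\log x$; the pole at $w=1$ contributes $O(1)$. By Theorem~\ref{thm:RS}(2), the same bound holds for the contribution of a single place $v$. Hence the power series $\log L(s,\tau_v\times\bar\tau_v)$ converges for $\Re s>\sigma$, as required.
\end{proof}

For $\tau,\tau'$ in $\CT$ and $\Re w>2$, define $D_{\tau,\tau'}$ by
\begin{equation} \label{eq:D}
\sum_v\sum_{k\geq 1}\frac{\lambda_{\tau}(v^k)\overline{\lambda_{\tau'}(v^k)}\log q_v}{q_v^{kw}} = \frac{[\tau=\tau']}{w-1}+D_{\tau,\tau'}(w).
\end{equation}
The orthogonality that we need is:

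\begin{prop} \label{prop:orth}
The function $D_{\tau,\tau'}$ extends holomorphically to $\Re w>1-2\delta$. For $\sigma\geq 1-2\delta+\eta$ and real $t,y$,
$$D_{\tau,\tau'}(\sigma+it-iy)\ll_{\eta}\log C(\tau,t)+\log C(\tau',y).$$
\end{prop}
\begin{proof}
The left side of~(\ref{eq:D}) differs from $-(L_f'/L_f)(w,\tau\times\bar\tau')$ only at the places where $\tau$ or $\tau'$ ramifies. By Lemma~\ref{lem:ram} and~(\ref{eq:local}), the coefficient of $q_v^{-kw}$ in either local series has modulus at most $m^2q_v^{k(1-2\delta)}\log q_v$. The difference is therefore holomorphic for $\Re w>1-2\delta$, and is $O_{\eta}(\log N_{\tau}N_{\tau'})$ in the stated range. Now apply Lemma~\ref{lem:logder} and Theorem~\ref{thm:RS}(3).
\end{proof}

\section{Counting twists} \label{sec:count}

We need a bound for the number of cusp forms of conductor at most $X$ in which the exponent is linear in $m$. The appendix to~\cite{BTZ} gives such a bound, with a better exponent than ours, for representations with normalized central character. Since normalizing can increase the analytic conductor, we include a version of the argument that needs no normalization. This section is unconditional.

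\begin{prop} \label{prop:count}
Let $\CF$ be a subset of $\CA(m)$ in which no two elements differ by a twist by $|\det|^{it}$, and suppose that $C(\tau,0)\leq X$ for all $\tau$ in $\CF$. Then $|\CF|\ll X^{3m+2}$.
\end{prop}
\begin{proof}
We may assume that $X$ is large and that all elements of $\CF$ have the same rank $j$. For finite $v$, call the multiset of the $\rho_a$, each taken up to unramified twist, the {\em type} of $\tau_v$.

We first count types. Consider a square-integrable representation of $\GL_d(K_v)$ of conductor exponent $f$. After an unramified twist, it corresponds under the Jacquet--Langlands correspondence~\cite{Rog} to an irreducible representation of $\Delta^{\times}/\varpi_v^{\mathbb Z}U^{f-d+1}$. Here $\Delta$ is a central division algebra of degree $d$ over $K_v$, and the $U^i$ are its unit groups. This quotient has order at most $mq_v^{mf}$. As conductors are additive, there are $O((f+1)^mq_v^{mf})$ types of conductor exponent $f$, and only one if $f=0$. Thus $\CF$ is a union of $O_{\epsilon}(X^{m+1+\epsilon})$ subsets $\CF'$, on each of which the type is constant at every finite place.

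Fix such an $\CF'$. Write $L_f(s,\tau\times\bar\tau') = \sum_{\mathfrak a}M_{\tau,\tau'}({\mathfrak a})N{\mathfrak a}^{-s}$, and regard $M({\mathfrak a})$ as a matrix indexed by $\CF'$. The local components at $v$ are obtained from fixed square-integrable representations by at most $m$ unramified twists $|\det|^{u_a}$. By~(\ref{eq:local}), $M_{\tau,\tau'}({\mathfrak p}_v^k)$ is a polynomial of degree at most $k$ in the numbers $q_v^{-u_a(\tau)}$, with coefficients depending on $\tau'$. So $M({\mathfrak p}_v^k)$ has rank at most $(k+1)^m$. Rank is submultiplicative under entrywise products, and hence $M({\mathfrak a})$ has rank $O_{\epsilon}(N{\mathfrak a}^{\epsilon})$.

Let $\phi\geq 0$ be smooth, supported in $[\frac12,3]$, and equal to $1$ on $[1,2]$. Set
$$Y=X^{2m+1/2}, \qquad G=\sum_{\mathfrak a}\phi(N{\mathfrak a}/Y)M({\mathfrak a}).$$
Then $G$ has rank $O_{\epsilon}(Y^{1+\epsilon})$. If $\tau\neq\tau'$, Mellin inversion and~(\ref{eq:left}) give $G_{\tau,\tau'}\ll_A X^{m(2A+1)}Y^{-A}$. For suitable $A$ this is $O(X^{-2m-2})$.

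On the other hand $G_{\tau,\tau}\geq 1$. Indeed, the $M_{\tau,\tau}({\mathfrak a})$ are nonnegative. If $\tau$ is unramified at ${\mathfrak p}$, Cauchy's identity shows that $M_{\tau,\tau}({\mathfrak p}^j)$ is at least the squared modulus of the determinant of the Satake parameter, which is $1$. Only $O(\log X)$ primes are ramified, so the prime ideal theorem provides such a ${\mathfrak p}$ with $Y\leq N{\mathfrak p}^j\leq 2Y$.

Every principal submatrix of $G$ of size at most $X^{2m+1}$ is therefore diagonally dominant, and hence invertible. Comparing with the rank of $G$, we find that $|\CF'|\ll_{\epsilon}Y^{1+\epsilon}$. The result follows.
\end{proof}

\begin{cor} \label{cor:sum}
The set $\CT$ is countable, and for $A>3m+3$,
$$\sum_{\tau\in\CT}\int_{\RR}C(\tau,t)^{-A}\log C(\tau,t)\,dt<\infty.$$
\end{cor}
\begin{proof}
We have $C(\tau,t)=C(\tau|\det|^{it},0)$. By the proposition, only $O(X^{3m+2})$ elements of $\CT$ satisfy $C(\tau,t)\leq X$ for some $t$. For each of these, the set of such $t$ has measure at most $2X$. Now sum over dyadic $X$.
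\end{proof}

\section{Archimedean components} \label{sec:infinity}

From now until the end of section~\ref{sec:fixed} we assume $Z(m,\delta)$, and fix an integer $n\geq(3m+7)/\delta$. Set
$$\eta=\frac1n,\qquad \sigma_0=\frac12+\delta-\eta,\qquad \sigma_1=\frac12-\delta+4\eta,$$
so that $1-\sigma_0<\sigma_1<\frac12<\sigma_0$. Let $T\geq 3$ be a large real number. Implied constants may now depend on $n$ and $\delta$, but never on $T$, $\tau$ or $t$.

Put $T_l=(2l-n-1)T$ for $1\leq l\leq n$. For each archimedean $v$, let $\Pi_v$ be the representation of $\GL_n(K_v)$ unitarily induced from the characters $|\cdot|_v^{iT_l}$. It is irreducible, spherical and tempered, and it has trivial central character.

For $\tau$ in $\CT$ of rank $j$, write $\varepsilon(s,\tau)=W_{\tau}(d_K^jN_{\tau})^{1/2-s}$, where $d_K$ is the absolute value of the discriminant and $|W_{\tau}|=1$. Define
$$\gamma_{\tau}(s)=(d_K^jN_{\tau})^{ns/2}\prod_{l=1}^nL_{\infty}(s+iT_l,\tau),$$
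$$Q_{\tau}(t)=\prod_{l=1}^nC(\tau,t+T_l),\qquad w_{\tau}(t)=Q_{\tau}(t)^{-\delta+3\eta}.$$
The functions $w_{\tau}$ will bound our unknowns. Their total size is measured by
$$\kappa=\sup_{\tau,t}w_{\tau}(t)+\sum_{\tau\in\CT}\int_{\RR}w_{\tau}(t)\log C(\tau,t)\,dt.$$
Since $\log C(\tau,t)\geq 1$, we have $\sum_{\tau}\|w_{\tau}\|_1\leq\kappa$ and $\|w_{\tau}\|_2\leq\kappa$.

\begin{lemma} \label{lem:kappa}
One has $Q_{\tau}(t)\gg C(\tau,t)^{n-1}$ and $Q_{\tau}(t)\geq T^{n-1}$. Moreover, $\kappa\to 0$ as $T\to\infty$.
\end{lemma}
\begin{proof}
Let $x=\mu_{\tau,a}+it$. If $|x|\geq 2nT$, then $|x+iT_l|\geq|x|/2$ for every $l$. Otherwise we use that $|x+iT_l|\geq T$ for all but at most one $l$. In both cases, $n-1$ of the numbers $3+|x+iT_l|$ are at least $\max(T,(3+|x|)/2n)$. This gives both lower bounds.

Our choice of $n$ ensures that $(n-1)(\delta-3\eta)>n\delta-\delta-3>3m+3$. The last claim thus follows from Corollary~\ref{cor:sum} and dominated convergence.
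\end{proof}

\begin{lemma} \label{lem:gamma}
The function $\gamma_{\tau}$ is holomorphic and nonzero for $\Re s\geq\sigma_1$. There is a constant $c$ such that, for real $t,u$,
$$\frac{\gamma_{\tau}(\sigma_1+it+iu)}{\gamma_{\tau}(\sigma_0+it)}\ll e^{c|u|}\,w_{\tau}(t)\,Q_{\tau}(t)^{-\eta/2},\qquad \frac{\gamma_{\tau}'}{\gamma_{\tau}}(\sigma_0+it)\ll\log Q_{\tau}(t).$$
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:ram}, the arguments $x=s+iT_l+\mu_{\tau,a}$ satisfy $\Re x\geq 4\eta$. In this region $(\Gamma_{\RR}'/\Gamma_{\RR})(x)=\frac12\log(3+|x|)+O(1)$. Hence
$$(\gamma_{\tau}'/\gamma_{\tau})(s)=\tfrac12\log Q_{\tau}(\Im s)+O(1)\qquad(\sigma_1\leq\Re s\leq\sigma_0).$$
We integrate this first horizontally and then vertically. The main term is real, so it does not affect the modulus on the vertical segment. It remains to note that $(\sigma_0-\sigma_1)/2=\delta-3\eta+\eta/2$.
\end{proof}

\section{Euler products with prescribed twists} \label{sec:euler}

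We regard a function on the line $\Re s=\sigma_0$ also as a function of $t=\Im s$; norms and derivatives of such functions are taken in $t$. Take $T$ large enough that $\kappa\leq 1/(2mn)$.

\begin{defn}
Let $\CB_{\tau}$ be the set of locally absolutely continuous functions $H$ on the line $\Re s=\sigma_0$ with $|H|\leq w_{\tau}$ and $\|H'\|_2\leq 1$, with the topology of uniform convergence. Let $\CB=\prod_{\tau\in\CT}\CB_{\tau}$, with the product topology.
\end{defn}

The elements of $\CB_{\tau}$ are uniformly H\"older continuous and tend uniformly to zero at infinity. The bound on $\|H'\|_2$ passes to uniform limits, by weak compactness in $L^2$. So $\CB_{\tau}$ is compact by the Arzel\`a--Ascoli theorem, and $\CB$ is a nonempty compact convex subset of a Fr\'echet space.

We will use the Wiener--Hopf splitting of these functions.

\begin{lemma} \label{lem:split}
Each $H$ in $\CB_{\tau}$ can be written as $H^++H^-$, where $H^+$ and $H^-$ are continuous on the half-planes $\Re s\geq\sigma_0$ and $\Re s\leq\sigma_0$ respectively, holomorphic in their interiors, and bounded by $1$. They depend continuously on $H$ in the uniform norm, and
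$$H^+(s)=\frac1{2\pi i}\int_{(\sigma_0)}\frac{H(z)}{s-z}\,dz\qquad(\Re s>\sigma_0).$$
\end{lemma}
\begin{proof}
Write $H(\sigma_0+it)=\int_{\RR}h(u)e^{-itu}\,du$. The Cauchy--Schwarz inequality with the weight $a^2+u^2$, for the optimal $a$, and Plancherel's theorem give
$$\|h\|_1^2\leq\|H\|_2\|H'\|_2\leq 1.$$
Let $H^+(s)$ and $H^-(s)$ be the integrals of $h(u)e^{-(s-\sigma_0)u}$ over $u>0$ and $u<0$. The formula for $H^+$ follows from Fourier inversion. Convergence in $\CB_{\tau}$ implies convergence in $L^2$, so the same inequality, applied to differences, proves continuity.
\end{proof}

The next lemma produces tempered Satake parameters with prescribed power sums. It uses a classical device for placing the zeros of a polynomial on the unit circle (see~\cite{LS}).

\begin{lemma} \label{lem:SU}
Let $b_k$, for $1\leq k<n/2$, be complex numbers with $\sum|b_k|\leq\frac12$. Then there is a conjugacy class $g$ in $\SU(n)$, depending continuously on the $b_k$, with $\tr g^k=kb_k$ for $1\leq k<n/2$.
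\end{lemma}
\begin{proof}
Let $E(x)$ be the sum of the terms of degree less than $n/2$ in $\exp(-\sum b_kx^k)$. For $|x|\leq 1$ we have $|E(x)-1|\leq e^{1/2}-1<1$. Put $E^*(x)=x^n\overline{E(1/\bar x)}$ and $P=E+(-1)^nE^*$.

The quotient $E^*/E$ is holomorphic on the closed unit disc, has modulus $1$ on its boundary, and vanishes at $0$. Thus $P$ has no zeros with $|x|<1$. The zeros of $P$ are stable under $x\mapsto 1/\bar x$, so they all lie on the unit circle. Since $P$ has constant term $1$ and leading term $(-x)^n$, we have $P(x)=\det(1-gx)$ with $g$ in $\SU(n)$. Finally, $P$ agrees with $\exp(-\sum b_kx^k)$ in degrees less than $n/2$, and taking logarithms gives the traces.
\end{proof}

Now let $H=(H_{\tau})$ lie in $\CB$. For finite $v$ and $k\geq 1$, set
\begin{equation} \label{eq:b}
b(v^k)=\log q_v\sum_{\tau\in\CT}\overline{\lambda_{\tau}(v^k)}\ \frac1{2\pi i}\int_{(\sigma_0)}H_{\tau}(z)\,q_v^{k(z-1)}\,dz.
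\end{equation}
By Lemma~\ref{lem:ram},
\begin{equation} \label{eq:bsmall}
|b(v^k)|\leq m\kappa\,q_v^{-k\eta}\log q_v.
\end{equation}
As $q_v^{\eta}-1\geq\eta\log q_v$, this gives $\sum_k|b(v^k)|\leq mn\kappa\leq\frac12$. Let $g_v$ be the class that Lemma~\ref{lem:SU} attaches to the $b(v^k)$ with $k<n/2$, and let $\Pi_v$ be the unramified tempered representation with Satake parameter $g_v$. Together with the archimedean components of section~\ref{sec:infinity}, these define an irreducible admissible representation $\Pi(H)$ of $\GL_n(\AA)$ with trivial central character.

\begin{prop} \label{prop:euler}
There are functions $R_{\tau}$, holomorphic for $\Re s>\sigma_1-\eta$, such that for $\Re s>3$,
$$L_f(s,\Pi(H)\times\tau)=\exp\big(H_{\tau}^+(s)+R_{\tau}(s)\big).$$
For each $s$ and $\tau$, the value $R_{\tau}(s)$ depends continuously on $H$. There is a constant $c_1$, independent of $T$ and $H$, with
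$$|R_{\tau}(s)|\leq c_1+c_1\kappa\log C(\tau,\Im s).$$
\end{prop}
\begin{proof}
Each $\Pi_v$ is induced from unramified characters, so
$$\log L_f(s,\Pi(H)\times\tau)=\sum_{v,k}\frac{\tr g_v^k}{k}\,\lambda_{\tau}(v^k)q_v^{-ks}.$$
Compare this with the series in which $(\tr g_v^k)/k$ is replaced by $b(v^k)$. In the latter we substitute~(\ref{eq:b}) and apply~(\ref{eq:D}) with $w=s-z+1$; for $\Re s>3$ everything converges absolutely. The polar term of~(\ref{eq:D}) contributes $H_{\tau}^+(s)$. The identity therefore holds with
\begin{align*}
R_{\tau}(s)={}&\sum_{\tau'\in\CT}\frac1{2\pi i}\int_{(\sigma_0)}H_{\tau'}(z)D_{\tau,\tau'}(s-z+1)\,dz\\
&+\sum_v\sum_{k\geq n/2}\Big(\frac{\tr g_v^k}{k}-b(v^k)\Big)\lambda_{\tau}(v^k)q_v^{-ks}.
\end{align*}

Suppose that $\Re s>\sigma_1-\eta$. Then $\Re(s-z+1)>1-2\delta+4\eta$. By Proposition~\ref{prop:orth} and the definition of $\kappa$, the first sum converges locally uniformly and is $O(\kappa\log C(\tau,\Im s))$. By Lemma~\ref{lem:ram}, the second is bounded termwise by
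$$3m\sum_v\sum_{k\geq n/2}q_v^{-3k\eta}\ll\sum_vq_v^{-3/2}\ll 1.$$
These majorants are independent of $H$, so continuity in $H$ follows from dominated convergence.
\end{proof}

\section{A fixed point argument} \label{sec:fixed}

We first write out the functional equation that we wish to impose. Each $\Pi_v$ is induced from unramified characters whose product is trivial, and local $\varepsilon$-factors are exponential functions of $s$. Hence $\varepsilon(s,\Pi(H)\times\tau)=\varepsilon(s,\tau)^n$. Since $\Pi(H)$ and $\tau$ are unitary, the dual $L$-function is $\overline{L(\bar s,\Pi(H)\times\tau)}$. Put
$$\Lambda_{\tau}(s)=\gamma_{\tau}(s)L_f(s,\Pi(H)\times\tau).$$
Then $L(s,\Pi(H)\times\tau)$ is nice if, and only if, $\Lambda_{\tau}$ is entire, bounded in vertical strips, and satisfies
\begin{equation} \label{eq:FE}
\Lambda_{\tau}(s)=W_{\tau}^n\,\overline{\Lambda_{\tau}(1-\bar s)}.
\end{equation}

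For $H$ in $\CB$, define
$$A_{\tau}(s)=\exp\big(R_{\tau}(s)-H_{\tau}^-(s)\big)\qquad(\sigma_1\leq\Re s\leq\sigma_0).$$
This function is continuous on the closed strip, holomorphic in its interior, and of polynomial growth. For $\Re s\neq\sigma_1$, let
$$J_{\tau}(s)=\frac1{2\pi i}\int_{(\sigma_1)}\gamma_{\tau}(z)A_{\tau}(z)\frac{e^{(z-s)^2}}{z-s}\,dz.$$
For $1-\sigma_1<\Re s\leq\sigma_0$, let
$$U_{\tau}(s)=\frac{J_{\tau}(s)+W_{\tau}^n\,\overline{J_{\tau}(1-\bar s)}}{\gamma_{\tau}(s)A_{\tau}(s)}.$$

\begin{prop} \label{prop:nice}
Suppose that $\exp H_{\tau}=1+U_{\tau}$ on the line $\Re s=\sigma_0$. Then $L(s,\Pi(H)\times\tau)$ is nice.
\end{prop}
\begin{proof}
For $\Re s<\sigma_0$, let $I(s)$ be given by the same integral as $J_{\tau}(s)$, but taken over the line $\Re z=\sigma_0$. The function
$$\Xi(s)=I(s)+W_{\tau}^n\,\overline{I(1-\bar s)}$$
is holomorphic for $1-\sigma_0<\Re s<\sigma_0$. It satisfies~(\ref{eq:FE}), because $|W_{\tau}|=1$.

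Moving the contour shows that $I=J_{\tau}$ for $\Re s<\sigma_1$, and that $I=\gamma_{\tau}A_{\tau}+J_{\tau}$ for $\sigma_1<\Re s<\sigma_0$. The product $\gamma_{\tau}A_{\tau}$ is bounded, as $\gamma_{\tau}$ decays exponentially. Using whichever contour is farther from $s$, we see that $\Xi$ is bounded. We also see that
$$\Xi=\gamma_{\tau}A_{\tau}(1+U_{\tau})\qquad(1-\sigma_1<\Re s<\sigma_0).$$
So $\Xi$ extends continuously to the line $\Re s=\sigma_0$. By assumption, its value there is
$$\gamma_{\tau}A_{\tau}\exp H_{\tau}=\gamma_{\tau}\exp(H_{\tau}^++R_{\tau}).$$

By Proposition~\ref{prop:euler}, the right side is a continuation of $\Lambda_{\tau}$ that is holomorphic for $\Re s>\sigma_0$. It is continuous up to the line, and bounded in vertical strips. By Morera's theorem the two functions glue, so $\Lambda_{\tau}$ is holomorphic for $\Re s>1-\sigma_0$. It satisfies~(\ref{eq:FE}) for $1-\sigma_0<\Re s<\sigma_0$, and this equation extends it to an entire function that is bounded in vertical strips.
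\end{proof}

It remains to solve the equations of Proposition~\ref{prop:nice} for all $\tau$ simultaneously.

\begin{prop} \label{prop:map}
If $T$ is sufficiently large, then $H\mapsto(\log(1+U_{\tau}))_{\tau\in\CT}$ defines a continuous map from $\CB$ to itself.
\end{prop}
\begin{proof}
Take $T$ large enough that $c_1\kappa\leq\eta/8$. Write $s=\sigma_0+it$, $Q=Q_{\tau}(t)$ and $w=w_{\tau}(t)$. We have $C(\tau,t+u)\leq C(\tau,t)(1+|u|)^{m[K:{\mathbb Q}]}$. So Lemmas~\ref{lem:kappa} and~\ref{lem:split} and Proposition~\ref{prop:euler} give
$$A_{\tau}(s)^{-1}\ll Q^{\eta/8},\qquad A_{\tau}(\sigma_1+it+iu)\ll Q^{\eta/8}(1+|u|)^{m[K:{\mathbb Q}]}.$$

Both $s$ and $1-\bar s$ have imaginary part $t$, and both lie at distance at least $3\eta$ from the line $\Re z=\sigma_1$. At $z=\sigma_1+it+iu$, the kernels defining $J_{\tau}(s)$ and $J_{\tau}(1-\bar s)$ are thus $O(e^{-u^2/2})$. The same is true of their derivatives in $t$, taken with $z$ fixed. By Lemma~\ref{lem:gamma}, the numerator of $U_{\tau}(s)$ and its derivative are therefore $O(|\gamma_{\tau}(s)|\,wQ^{-3\eta/8})$.

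Cauchy's estimate gives $R_{\tau}'(s)\ll\log Q$. Together with Lemma~\ref{lem:gamma}, this shows that the logarithmic derivative of the denominator is $O(\log Q+|(H_{\tau}^-)'|)$ almost everywhere. Consequently
$$U_{\tau}\ll wQ^{-\eta/4},\qquad U_{\tau}'\ll wQ^{-\eta/4}\big(\log Q+|(H_{\tau}^-)'|\big).$$
The constants are independent of $T$, $H$, $\tau$ and $t$, and $Q\geq T^{n-1}$. For large $T$ we thus have
$$|U_{\tau}|\leq\tfrac12w\leq\tfrac12,\qquad|U_{\tau}'|\leq\tfrac12w\big(1+|(H_{\tau}^-)'|\big).$$

The principal value $\widetilde H_{\tau}=\log(1+U_{\tau})$ is then defined, and $|\widetilde H_{\tau}|\leq w_{\tau}$. By Plancherel's theorem $\|(H_{\tau}^-)'\|_2\leq\|H_{\tau}'\|_2\leq 1$, so
$$\|\widetilde H_{\tau}'\|_2\leq\|w_{\tau}\|_2+\|w_{\tau}\|_{\infty}\leq 2\kappa\leq 1.$$
Hence $\widetilde H$ lies in $\CB$.

By Lemma~\ref{lem:split} and Proposition~\ref{prop:euler}, each value of $A_{\tau}$ depends continuously on $H$. By dominated convergence, so does each value of $\widetilde H_{\tau}$. On the compact set $\CB_{\tau}$ pointwise and uniform convergence agree, so the map is continuous.
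\end{proof}

\begin{cor} \label{cor:fixed}
For $T$ sufficiently large, there is an $H$ in $\CB$ such that $L(s,\Pi(H)\times\tau)$ is nice for every $\tau$ in $\CT$.
\end{cor}
\begin{proof}
By the Schauder--Tychonoff theorem, the map of Proposition~\ref{prop:map} has a fixed point. Apply Proposition~\ref{prop:nice}.
\end{proof}

\section{The rank of the twists in the converse theorem} \label{sec:main}

We now return to the questions of the introduction. The known upper bound, and the conjecture that we wish to compare with it, are as follows.

\begin{thm}[\cite{CPS2}; see also~\cite{CPS3}, Theorem 1] \label{thm:CPS}
Let $n\geq 3$. If $L(s,\Pi\times\tau)$ is nice for all cuspidal $\tau$ of rank at most $n-2$, then $\Pi$ is a cuspidal automorphic representation.
\end{thm}

\begin{conj}[\cite{CPS2}, last section] \label{conj:CPS}
If $L(s,\Pi\times\chi)$ is nice for every idele class character $\chi$, then $\Pi$ is quasi-automorphic.
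\end{conj}

Our main result is:

\begin{thm} \label{thm:main}
Let $K$ be a number field, assume $Z(m,\delta)$, and let $n\geq(3m+7)/\delta$. Then there is an irreducible admissible representation $\Pi$ of $\GL_n(\AA)$ such that:
\begin{enumerate}
\item $\Pi$ has trivial central character, and every $\Pi_v$ is spherical and tempered,
\item $L(s,\Pi\times\tau)$ is nice for every cuspidal automorphic representation $\tau$ of $\GL_j(\AA)$ with $1\leq j\leq m$, and
\item $\Pi$ is not quasi-automorphic.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\Pi=\Pi(H)$, with $H$ as in Corollary~\ref{cor:fixed}. Property (1) holds by construction. Every cuspidal representation of rank at most $m$ is a twist of an element of $\CT$ by a complex power of $|\det|$. Such a twist only translates $s$, so (2) holds.

Suppose that $\Pi$ agrees with an automorphic representation outside a finite set $S$ of places, which we may take to contain the archimedean places. By~\cite{La} there are cuspidal representations $\pi_1,\dots,\pi_r$ such that, after enlarging $S$, each $g_v$ with $v \notin S$ is the direct sum of their Satake parameters. The eigenvalues of $g_v$ have modulus $1$, so the $\pi_a$ have unitary central characters and are therefore unitary. By Theorem~\ref{thm:RS}(1) and~(\ref{eq:local}), applied in rank $n$, the function
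$$\prod_{a,b}L^S(s,\pi_a\times\bar\pi_b)=\exp\sum_{v\notin S}\sum_{k\geq 1}\frac{|\tr g_v^k|^2}{kq_v^{ks}}$$
has a pole at $s=1$. On the other hand, $\tr g_v=b(v)\ll q_v^{-\eta}\log q_v$ by~(\ref{eq:bsmall}), and $|\tr g_v^k|\leq n$ for all $k$. So the double sum converges at $s=1$. This contradiction proves (3).
\end{proof}

Taking $\delta=\frac14$ determines the order of growth of $m(n)$.

\begin{cor} \label{cor:order}
Assume GRH for Rankin--Selberg $L$-functions over $K$. Then for all $n\geq 3$,
$$\frac{n-28}{12}<m(n)\leq n-2.$$
Conjecture~\ref{conj:CPS} fails for every $n\geq 40$, and for this it suffices to assume GRH for Hecke $L$-functions over $K$.
\end{cor}
\begin{proof}
By Theorem~\ref{thm:main}, $m(n)>m$ whenever $m\geq 1$ and $n\geq 12m+28$. The case $m=1$ uses only $Z(1,\frac14)$. The upper bound is Theorem~\ref{thm:CPS}.
\end{proof}

The contrapositive of Theorem~\ref{thm:main} gives a statement that needs no hypothesis.

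\begin{cor}
Suppose that, for some fixed $m$, twists of rank at most $m$ detect quasi-automorphy on $\GL_n$ over $K$ for infinitely many $n$. Then the real parts of the zeros of the functions $L_f(s,\tau\times\bar\tau')$, with $\tau,\tau'$ in $\CA(m)$, have supremum $1$.
\end{cor}
\begin{proof}
Otherwise $Z(m,\delta)$ holds for some $\delta>0$, and Theorem~\ref{thm:main} applies to all sufficiently large $n$.
\end{proof}

\end{document}
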